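\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textbf{#1}}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
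\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Viscous Saint-Venant System]{Finite-time Formation of a Cusp on the Vacuum Free Boundary for the 2-D Viscous Saint-Venant System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The vacuum free boundary problem for the viscous Saint-Venant system has global classical solutions for large data in one dimension and under radial symmetry. We prove that this fails for general two-dimensional flows with the viscous force $\dive(\rho\nabla u)$. For every mass there is a solution, of class $C^\infty$ up to a physical vacuum boundary, whose boundary develops a semicubical cusp at a finite time $T$. No external force is applied, the depth and the velocity stay bounded, and the boundary never touches itself. The curvature grows like $(T-t)^{-2}$, and the gradients of the depth and the velocity grow like $(T-t)^{-1}$. The proof has three parts. First, the complex Burgers equation yields an exact solution of the system without inertia and pressure, in which a dry parabola closes. Second, the linearization at this solution has only finitely many growing or slowly decaying modes in a weighted Sobolev space. Finally, a bound on the acceleration that is uniform up to time $T$ shows that inertia and pressure are of lower order at the tip.
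\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An isentropic viscous fluid with density $\rho\ge0$ and velocity $u$ obeys the compressible Navier-Stokes system (\textbf{CNS})
\begin{equation}\label{cns}
\rho_t+\dive(\rho u)=0,\qquad (\rho u)_t+\dive(\rho u\otimes u)+\nabla\rho^\gamma=\dive\mathbb T .
\end{equation}
When $\gamma=2$ and the stress $\mathbb T$ is proportional to $\rho$, this is the viscous Saint-Venant system, and $\rho$ is the depth of a shallow layer of water \cite{BD,GP}. We study its two-dimensional (2-D) vacuum free boundary problem (\textbf{VFBP}):
\begin{equation}\label{sv}
\begin{cases}
\rho_t+\dive(\rho u)=0&\text{in }\Omega(t),\\
(\rho u)_t+\dive(\rho u\otimes u)+\nabla\rho^2=\dive(\rho\nabla u)&\text{in }\Omega(t),\\
\rho>0&\text{in }\Omega(t),\\
\rho=0,\quad \text{normal velocity of }\Gamma(t)=u\cdot\mathbf n&\text{on }\Gamma(t):=\partial\Omega(t).
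\end{cases}
\end{equation}
Here $\Omega(t)\subset\RR^2$ is the bounded wet region, $y\in\Omega(t)$ is the Eulerian coordinate, and $\mathbf n$ is the outer unit normal. The depth is required to meet the physical vacuum condition
\begin{equation}\label{pv}
-\infty<\partial_{\mathbf n}\rho<0\quad\text{on }\Gamma(t).
\end{equation}

Both the inertia and the viscosity in \eqref{sv} vanish on $\Gamma(t)$. Local classical solutions were constructed by Li-Wang-Xin in one dimension \cite{LWX1} and in two dimensions \cite{LWX2}. Xin-Zhang-Zhu \cite{XZZ} proved that the 1-D solutions are global for data of any size. Chen-Zhang-Zhu \cite{CZZ} extended this to spherically symmetric flows in two and three dimensions, including shallow water; see also Huang-Lei-Meng \cite{HLM} for global axisymmetric solutions of related problems. The question left by these works is whether large classical solutions of the 2-D \textbf{VFBP} remain classical without radial symmetry.

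The known singularities of viscous flows do not decide this question. The implosions of Merle-Rapha\"el-Rodnianski-Szeftel \cite{MRRS}, Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG} and, for degenerate viscosities, Chen-Liu-Zhu \cite{CLZ} are three-dimensional and occur in the interior, with unbounded density and with viscosity acting as a perturbation. For the incompressible free boundary Navier-Stokes equations, Castro-C\'ordoba-Fefferman-Gancedo--G\'omez-Serrano \cite{CCFGG} and Coutand-Shkoller \cite{CS} found splashes, in which two regular arcs of the boundary collide. Cusps appear in exact solutions of the incompressible Stokes equations with a sink and no inertia; see Howison-Richardson \cite{HR} and the survey of Eggers-Fontelos \cite{EF}. We know of no earlier published example of a singularity for \eqref{sv}.

In this paper we answer the question for \eqref{sv} in the negative: a smooth physical vacuum boundary can fold into a cusp in finite time.

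We identify $\RR^2$ with $\mathbb C$ and write $z=z_1+iz_2$, $e_2=(0,1)$ and $B_r=\{|z|<r\}$. For a complex-valued field $V$ we put $V\cdot\nabla=\re V\,\partial_1+\im V\,\partial_2$. A complex-valued function $v$ is called \emph{symmetric} if $v(\bar z)=\overline{v(z)}$. The relation $a\sim b$ means $C^{-1}a\le b\le Ca$.

\subsection{Main result in Lagrangian coordinates}

Label the particles by the points $x$ of a smooth bounded domain $\cO$. Let $\eta(t,x)$ be the position of a particle, $U(t,x)$ its velocity, and $J=\det D\eta$. We do not require $\eta(0,\cdot)$ to be the identity. Then $\rho\circ\eta=m_0/J$ for a fixed weight $m_0$, and for smooth solutions \eqref{pv} amounts to
\begin{equation}\label{m0}
m_0\in C^\infty(\bar\cO),\qquad m_0\sim\dist(\cdot,\partial\cO).
\end{equation}
By Piola's identity, \eqref{sv} becomes
\begin{equation}\label{lag}
m_0U_t=\dive\big(m_0(\bA\nabla U-\bP)\big),\qquad \eta_t=U\qquad\text{in }\cO,
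\end{equation}
where $\bA=(D\eta^{\top}D\eta)^{-1}$, and $\bP=m_0J^{-1}(D\eta)^{-1}e_j$ in the equation for the component $U^j$.

\begin{Definition}
A smooth solution of \eqref{lag} on $[0,T)$ is a pair $(U,\eta)\in C^\infty([0,T)\times\bar\cO)$ with $J>0$ on $[0,T)\times\bar\cO$ that satisfies \eqref{lag} pointwise.
\end{Definition}

\begin{Theorem}\label{thm1}
Let $M>0$. There exist a smooth bounded convex domain $\cO$ with $\cO\cap B_1=\{z_1>0\}\cap B_1$, a weight $m_0$ satisfying \eqref{m0} and $\int m_0=M$, a time $T\in(0,\infty)$, and a smooth solution of \eqref{lag} on $[0,T)$ such that:
\begin{enumerate}
\item[$\mathrm{i)}$] $\eta(t,\cdot)$ is an embedding of $\bar\cO$ for every $t<T$, and $J(t,0)\sim T-t$.
\item[$\mathrm{ii)}$] There are constants $\eps,g,k_*>0$ and $\nu>3$, real functions $y_0(t)$ and $\tau(t)>0$ with $\tau\to0$ and $k:=-\tau'\to k_*$ as $t\to T$, and time-dependent diffeomorphisms $x\mapsto z$ of $\bar\cO$ fixing $\partial\cO$ pointwise, for which
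\begin{equation}\label{exp}
\begin{aligned}
\eta&=y_0(t)+z^2+2\tau z+i\eps(z_2^3-z_1^2z_2)+O(\lambda^{\nu}),\\
U&=y_0'(t)-2ikz_2+O(\lambda^{7/4}),\qquad \rho\circ\eta=gz_1\big(1+O(\lambda)\big).
\end{aligned}
\end{equation}
Here $\lambda=\tau+|z+\tau|$. The expansions are uniform for $t<T$ and $|z|\le1$. They may be differentiated twice in $z$, with the loss of one power of $\lambda$ for each derivative.
\end{enumerate}
\end{Theorem}

\subsection{Main result in Eulerian coordinates}

\begin{Theorem}\label{thm2}
For any $M>0$ and $T>0$, the {\rm\textbf{VFBP}} \eqref{sv} has a solution of mass $M$ on $[0,T)$ with the following properties.
\begin{enumerate}
\item[$\mathrm{i)}$] For $0\le t<T$, the boundary $\Gamma(t)$ is a $C^\infty$ Jordan curve, $(\rho,u)$ is $C^\infty$ in space and time up to $\Gamma(t)$, and \eqref{pv} holds.
\item[$\mathrm{ii)}$] One has $\rho+|u|\le C$ and $|\nabla\rho|+|\nabla u|\le C(T-t)^{-1}$.
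\item[$\mathrm{iii)}$] Let $\kappa$ be the curvature of $\Gamma(t)$. There are $c_1,c_2>0$ such that, along one boundary particle and as $t\to T$,
\[
(T-t)^2|\kappa|\to c_1,\qquad (T-t)|\nabla\rho|\to c_2,\qquad (T-t)\dive u\to-1 .
\]
\item[$\mathrm{iv)}$] As $t\to T$, $\Gamma(t)$ converges to a Jordan curve that is regular and of class $C^2$ except at one point $y_*$. Near $y_*$ it is the semicubical cusp
\[
\ell\mapsto y_*-\ell^2+ic_3\ell^3+O(|\ell|^\nu),\qquad c_3>0,\quad\nu>3,
\]
whose interior is dry.
\end{enumerate}
\end{Theorem}

\begin{Remark}
The singularity is local. Since $J\to0$ and $|\kappa|\to\infty$, the smooth solution cannot be continued even if the fluid is allowed to overlap itself. In one dimension $\eta_x$ is constant in time on the vacuum boundary, a fact used in \cite{XZZ}. In two dimensions the boundary can be compressed along itself, and this compression produces the cusp.
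\end{Remark}

\begin{Remark}\label{scaling}
The scaling $(\rho,u)\mapsto(L^2\rho,Lu)(L^2t,Ly)$ preserves \eqref{sv} and the mass. Taking $L$ small, one finds singular solutions whose initial energy, and whose initial $C^j$ norm for any given $j$, are arbitrarily small.
\end{Remark}

\begin{Remark}
The stresses $\rho\nabla u$ and $\frac12\rho(\nabla u+\nabla u^\top)$ are both used for shallow water. They agree for 1-D flows and for radial flows. After relabelling by $\eta(0,\cdot)$, \eqref{lag} is exactly the Lagrangian system $(*1)$ solved in \cite{LWX2}, although the Eulerian problem is displayed there with the symmetric gradient. Our exact solution relies on the form $\rho\nabla u$, and we prove nothing for the symmetric gradient. We also do not claim that the singularity is stable: finitely many parameters in the data are tuned.
\end{Remark}

The paper is arranged as follows. \S\ref{s2} introduces the exact solution and the coordinates adapted to it. \S\ref{s3} treats the linearized problem. \S\ref{s4} contains the local theory and the initial data. The estimates up to the singular time are proved in \S\ref{s5}, and the theorems in \S\ref{s6}. The results quoted from the literature are stated in Appendix \ref{app}.

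\section{Reformulations and the main strategy}\label{s2}

\subsection{An exact solution without inertia and pressure}

Let $z(t,y)$ be holomorphic in $y$ and solve the complex Burgers equation $z_t=(z^2)_y$. Put $\rho=\re z$ and $u=-2i\im z$. The real part of the equation is $\rho_t+\dive(\rho u)=0$. Moreover $\dive(\rho\nabla u)=0$, because $\re z$ and $\im z$ are conjugate harmonic functions. We use the solution defined by $y=z^2+2(T-t)z$, whose dry region is a parabola that closes onto a half-line at time $T$.

On $\Pi=\{z_1>0\}$ and for $\tau>0$, set
\[
f=z^2+2\tau z,\qquad h=h_1+ih_2=\frac1{z+\tau}=\frac2{f'},\qquad V=z_1h,\qquad\lambda=\tau+|z+\tau| .
\]
Then $h_1>0$, $|V|\le1$ and $\max\{|z|,\tau\}\le\lambda\le|f'|\le2\lambda$. Direct calculation gives
\begin{equation}\label{exact}
(-\partial_\tau+V\cdot\nabla)f=-2iz_2,\qquad \partial_\tau(z_1|f'|^2)=8z_1(z_1+\tau)=\dive(z_1|f'|^2V).
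\end{equation}

\subsection{Reformulations}

Fix a smooth bounded convex domain $\cO\subset\Pi$, invariant under conjugation, with $\cO\cap B_5=\Pi\cap B_5$. Fix $d\in C^\infty(\bar\cO)$, even in $z_2$, with $d\sim\dist(\cdot,\partial\cO)$ and $d=z_1$ in $B_4$. Let $0\le\chi\le1$ be a radial function in $C_c^\infty(B_1)$ that equals $1$ on $B_{1/2}$. For a small $\tau_0>0$ we take
\[
m_0=g\,d\,|f'(\cdot,\tau_0)|^2,
\]
where the constant $g\sim1$ is determined by $\int m_0=M$.

Let $(U,\eta)$ be a symmetric smooth solution. Define the real functions
\begin{equation}\label{mod}
k(t)=\frac i2\partial_2U(t,0),\qquad \tau(t)=\tau_0-\int_0^tk,\qquad y_0(t)=\int_0^tU(t',0)\,\dd t',
\end{equation}
and suppose that $k,\tau>0$. Let $\tilde V=\chi(z/4)V$, and let $\Phi_\tau$ solve $-\partial_\tau\Phi_\tau=\tilde V(\Phi_\tau,\tau)$ with $\Phi_{\tau_0}=\mathrm{id}$. This flow fixes $\partial\cO$ pointwise. We use the coordinate $z=\Phi_{\tau(t)}(x)$ and keep the letters $\eta,U,\rho$ for the corresponding functions of $z$. The derivative along particles is $k\cD$, where
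\[
\cD=-\partial_\tau+\tilde V\cdot\nabla .
\]
Write the mass density in the coordinate $z$ as $m=g\varrho|f'|^2$. By \eqref{exact} and $|V|\le1$, we have $\varrho=z_1$ in $B_1$. Trajectories outside $B_{1/2}$ stay away from the origin for small $\tau_0$. Hence $\varrho/d\sim1$, and all derivatives of $\varrho/d$ are bounded uniformly in $0<\tau\le\tau_0$.

Let $\eps>0$ be a small constant, and put
\[
\phi=z_2^3-z_1^2z_2,\qquad\Psi=i\phi,\qquad\psi=V\cdot\nabla\Psi,\qquad q=z_2^2-\tfrac12z_1^2 .
\]
The unknowns are the acceleration $a=k\cD U$ and
\begin{equation}\label{unk}
W=\eta-y_0-f-\eps\Psi,\qquad v=\frac{U-U(t,0)}k+2iz_2,\qquad w=\cD W .
\end{equation}
By \eqref{exact}, $w=v-\eps\psi$ in $B_2$. Outside $B_{1/2}$, $w-v$ is bounded with all derivatives. Since $\psi=0$ on $\{z_1=0\}$, \eqref{mod} gives
\begin{equation}\label{norm}
v=\partial_2v=w=\partial_2w=0\quad\text{at }z=0 .
\end{equation}
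We have $D_z\eta=Df\,(I+E)$, where $E$ is the real matrix with columns $\frac12h\,\partial_j(\eps\Psi+W)$, $j=1,2$. As $f$ is conformal, the momentum equation reads
\begin{equation}\label{mom}
\dive\big(\varrho A(\nabla v-2ie_2)\big)=\varrho F_0,
\end{equation}
with
\begin{equation}\label{coef}
A=\big((I+E)^\top(I+E)\big)^{-1},\qquad F_0=\frac{|f'|^2}k\,(a+2\nabla_y\rho),\qquad\rho=\frac{g\varrho}{\det(I+E)} .
\end{equation}
The part of $(I-A)(-2ie_2)$ that is linear in $E$ equals $G[\eps\Psi+W]$, where
\begin{equation}\label{G}
G[W]=-i\big(\re(h\partial_2W)+\im(h\partial_1W),\ 2\im(h\partial_2W)\big).
\end{equation}
Denote $\dive_*G=z_1^{-1}\dive(z_1G)$ and $\Delta_*=\dive_*\nabla$. If $z_1$ is read as the distance to an axis, $\Delta_*$ is the Laplacian on axisymmetric functions in $\RR^3$. Without $F_0$, the linearized system is
\[
(-\partial_\tau+V\cdot\nabla)W=w,\qquad\Delta_*w=\dive_*G[W].
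\]
The pair $(\Psi,\psi)$ solves it. This mode will keep the two sides of the cusp apart.

\begin{Lemma}\label{mode}
$\Delta_*\psi=\dive_*G[\Psi]$ and $\Delta_*q=0$.
\end{Lemma}

\begin{proof}
Define real functions $X,Y$ by $X-iY=h(\partial_1\phi-i\partial_2\phi)$. Then $\psi=iz_1X$ and $G[\Psi]=-i(h_1\partial_1\phi-h_2\partial_2\phi,\,2h_1\partial_2\phi)$. Since $h$ is holomorphic, $\partial_1X+\partial_2Y=h_1\Delta\phi$ and $\partial_2X-\partial_1Y=h_2\Delta\phi$. Therefore
\[
z_1(\nabla\psi-G[\Psi])=i(-\partial_2,\partial_1)(z_1^2Y)+iz_1(z_1\Delta\phi+2\partial_1\phi)(h_1,h_2).
\]
The first term on the right is divergence free, and $z_1\Delta\phi+2\partial_1\phi=0$. The second claim is immediate.
\end{proof}

\subsection{Weighted spaces and local rescaling}

On $\cO$, and on $\Pi$ with $d=z_1$, let $H^n_\sigma$ be the space with norm
\[
\|v\|_{n,\sigma}^2=\sum_{j=0}^n\int\lambda^{2j-2\sigma-3}|\nabla^jv|^2\,d\,\dd z .
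\]
The norm depends on $\tau$ through $\lambda$. If $v(z)=\tau^{\alpha}\hat v(z/\tau)$ on $\Pi$, then
\begin{equation}\label{scale}
\|v\|_{n,\sigma}=\tau^{\alpha-\sigma}\|\hat v\|_{n,\sigma}\big|_{\tau=1}.
\end{equation}
We write $v\in\cS^\sigma$ if $|\nabla^jv|\le C_j\lambda^{\sigma-j}$ for all $j$, with constants independent of $\tau$, $\tau_0$ and the parameters of the data. For example, $h\in\cS^{-1}$, $\tilde V\in\cS^0$, $\psi\in\cS^2$ and $\Psi\in\cS^3$. The properties of these spaces listed in Lemma \ref{A1} are used freely.

A \emph{cell} is a set $\bar\cO\cap\{|z-z_*|<cr\}$, where $z_*\in\bar\cO$, $r=\lambda(z_*)$ is evaluated at some time $t_*$, and $c$ is a small fixed constant. Label the particles by their coordinate $z=z_*+rx'$ at time $t_*$, and set
\[
t=t_*+r^4t',\qquad\eta=r^2\eta',\qquad U=rU',\qquad m|_{t=t_*}=r^3m' .
\]
Then \eqref{lag} turns into
\begin{equation}\label{cell}
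m'U'_{t'}=\dive\big(m'(\bA'\nabla U'-r^2\bP')\big),\qquad\eta'_{t'}=r^3U',
\end{equation}
where $\bA',\bP'$ are formed from $\eta',m'$ as before, and $U'_{t'}=r^3a$. The rescaled boundary and the weight $m'$ are smooth, and $m'$ is comparable to the distance to that boundary, uniformly over all cells.

\subsection{Main strategy}

Near the tip, the pressure in \eqref{cell} is small, and the flow map changes slowly on the viscous time scale. One therefore expects the linear system above to govern $W$. Two difficulties must be overcome. The nonlocal term of the linear system is not compact. In \S\ref{s3} we build a norm of high order $N$ in which this term is bounded independently of $N$, while the transport gives a damping of size $N$. Next, inertia is a singular perturbation. In \S\ref{s5} we bound $\int\rho|a|^4\,\dd y$ up to the singular time, after which \eqref{mom} can be treated as an elliptic equation at each time. The finitely many bad modes, and the coefficient of $q$ induced by the outer flow, are removed by a topological argument.

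The scheme of a dissipative operator plus a compact one, followed by Brouwer's theorem, is taken from \cite{MRRS,BCG}. Estimating the acceleration goes back to Hoff \cite{Hoff}. A square root is used to unfold a fluid domain in \cite{CCFGG}, and a closing parabola with a cubic correction is the generic cusp geometry of \cite{EF}. Branch points of the complex Burgers equation produce singularities in other settings in \cite{CCCF,KO}.

\section{Estimates for the linearized problem}\label{s3}

\subsection{Elliptic estimates}

Let $|\cdot|_2$ be the norm of $L^2(\Pi,z_1\dd z)$. Given $n\ge2$, write
\[
v_{(j)}=\partial_1^j\partial_2^{n-j}v,\qquad G_{(j)}=\partial_1^j\partial_2^{n-1-j}G,\qquad F_{(j)}=\partial_1^j\partial_2^{n-2-j}F .
\]

\begin{Lemma}\label{top}
Let $v,G,F$ have bounded support, and have respectively $1$, $n-1$ and $n-2$ derivatives in $L^2(z_1\dd z)$. If $\Delta_*v=\dive_*G+F$, then $v$ has $n$ derivatives in this space, and
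\begin{gather*}
\big(|v_{(0)}|_2^2+|v_{(1)}|_2^2\big)^{1/2}\le|G_{(0)}|_2+|F_{(0)}|_2,\\
|v_{(j)}|_2\le|G_{(j-1)}|_2+2\big(|G_{(j-2)}|_2+|F_{(j-2)}|_2+|v_{(j-2)}|_2\big),\qquad2\le j\le n .
\end{gather*}
\end{Lemma}

\begin{proof}
After mollifying in $z_2$, apply $\partial_2^{n-1}$ and test with $\partial_2^{n-1}\bar v$. This gives the first inequality. Next put $S=F+\partial_2G^2-\partial_2^2v$, so that $\partial_1(z_1(\partial_1v-G^1))=z_1S$. No constant of integration appears, because $1/z_1\notin L^2(z_1\dd z_1)$ near $0$. Hence
\[
\partial_1^2v=\partial_1G^1+S-\int_0^1\theta S(\theta z_1,z_2)\,\dd\theta .
\]
Apply $\partial_1^{j-2}\partial_2^{n-j}$, note that replacing $z_1$ by $\theta z_1$ multiplies the norm $|\cdot|_2$ by $\theta^{-1}$, and argue by induction on $j$.
\end{proof}

\begin{Lemma}\label{ell}
Let $n\ge4$. The following hold with constants independent of $\tau$.
\begin{enumerate}
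\item[$\mathrm{i)}$] Let $\sigma\in\{\frac74,\frac52\}$, $G\in H^{n-1}_{\sigma-1}(\Pi)$ and $F\in H^{n-2}_{\sigma-2}(\Pi)$. There is a unique $v\in H^n_\sigma(\Pi)$ with $\Delta_*v=\dive_*G+F$ and $\partial_2^jv(0)=0$ for $0\le j<\sigma$. It satisfies
\[
\|v\|_{n,\sigma}\le C\big(\|G\|_{n-1,\sigma-1}+\|F\|_{n-2,\sigma-2}\big).
\]
\item[$\mathrm{ii)}$] If $v\in C^\infty(\bar\cO)$, $\dive(\varrho(\nabla v-G))=\varrho F$ and $v(0)=\partial_2v(0)=0$, then
\[
\|v\|_{n,7/4}\le C\big(\|G\|_{n-1,3/4}+\|F\|_{n-2,-1/4}+\|v\|_{C^1(\bar\cO)}\big).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
For i), take $\tau=1$ by \eqref{scale}, and regard $F,G$ as an axisymmetric function and vector field on $\RR^3$. By Lemma \ref{A2}, solve $\Delta v_1=F$ with exponent $\sigma$ and, componentwise, $\Delta v_2=G$ with exponent $\sigma+1$. The average of $v_1+\dive v_2$ over rotations about the axis is a solution in $H^1_\sigma$. Lemma \ref{top}, applied with cut-offs on dyadic annuli for the orders $2,\dots,n$, bounds it in $H^n_\sigma$. The homogeneous solutions in this space are the axisymmetric harmonic polynomials of degree less than $\sigma$. They are spanned by $1,z_2$, together with $q$ if $\sigma=\frac52$. The conditions at $0$ fix them, with coefficients bounded by Lemma \ref{A1}.

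For ii), flatten $\partial\cO$ by conformal charts away from the origin. There the weight becomes $z_1$ times a smooth positive function, which only adds terms of lower order. Lemma \ref{top} with cut-offs thus gives the estimate outside $B_{1/4}$. Then apply i) to $\chi v$.
\end{proof}

For symmetric $W\in H^n_{7/2}(\Pi)$, let $\cK W$ be the solution of $\Delta_*\cK W=\dive_*G[W]$ given by Lemma \ref{ell} i) with $\sigma=\frac52$. By \eqref{G} and uniqueness, $\cK W$ is purely imaginary and odd in $z_2$, and
\begin{equation}\label{K}
\|\cK W\|_{n,5/2}\le C_n\|W\|_{n,7/2},\qquad\|\cK W\|_{n,7/4}\le C_n\|W\|_{n,11/4}.
\end{equation}
The second bound holds because the solution with $\sigma=\frac74$ is odd in $z_2$, and so also meets the normalization for $\sigma=\frac52$.

\subsection{Exponential dichotomy}

Put $s=-\log\tau$ and $W(z)=\tau^2\hat W(s,z/\tau)$. The equation $(-\partial_\tau+V\cdot\nabla)W=\cK W+R$ becomes
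\begin{equation}\label{ss}
\hat W_s=\cL\hat W+\tau^{-1}R(\tau\,\cdot),\qquad\cL=\cL_0+\cK,\quad\cL_0=2-\cV\cdot\nabla,\quad\cV=z+z_1h,
\end{equation}
where $h$ and $\cK$ are now taken at $\tau=1$. We keep $\tau=1$ in this subsection. Let $\cH$ be the real Hilbert space of symmetric functions in $H^N_{7/2}(\Pi)$.

The field $\cV$ is tangent to $\partial\Pi$, and $\cV-z\in\cS^0$. So $\cL_0$ generates a strongly continuous group on $\cH$, and the symmetric functions in $C_c^\infty(\bar\Pi)$ form a core. Since $\cK$ is bounded on $\cH$, the same is true of $\cL$.

\begin{Proposition}\label{dich}
There exist an integer $N\ge13$, numbers $\mu\in(1,\frac{11}{10})$ and $\delta>0$, a bounded projection $\mathsf P$ of $\cH$ onto a finite-dimensional space $\cH_u$, commuting with $e^{s\cL}$, and an inner product $(\cdot,\cdot)$ on $\cH_u$, such that
\[
\|e^{s\cL}(I-\mathsf P)\|\le Ce^{-(\mu+\delta)s}\quad(s\ge0),\qquad(\cL\omega,\omega)\ge(\delta-\mu)(\omega,\omega)\quad(\omega\in\cH_u).
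\]
\end{Proposition}

\begin{proof}
Let $W\in C_c^\infty(\bar\Pi)$ be symmetric, and use the notation $W_{(j)}$ with $n=N$. Put $c_0=1$, $c_j=N^{1-j}$ for $1\le j\le N$, and $\vartheta=z_1/\lambda\in[0,1]$. For a constant $\Lambda>0$, define
\[
Q(W)=\sum_{j=0}^Nc_j^2|W_{(j)}|^2,\qquad\dd\mathfrak m=e^{-\Lambda\vartheta}\lambda^{2N-10}z_1\,\dd z,\qquad[W,W]=\int Q(W)\,\dd\mathfrak m .
\]
Terms of lower order are measured by $\cR(W)=\|W\|_{N-1,4}^2+\|\cK W\|_{N-1,3}^2$.

\step{Step 1: The transport part.} We have
\[
|z+1|\,\cV\cdot\nabla\lambda=|z+1|^2-(z_1+1)+z_1\re\big(\overline{(z+1)}\,h\big).
\]
Also $\re\cV\ge z_1$ and $\dive_*\cV=3+2h_1+2z_1\re h'$. It follows that
\begin{equation}\label{flow}
1-\frac3\lambda\le\frac{\cV\cdot\nabla\lambda}\lambda\le1-\frac1\lambda,\qquad\cV\cdot\nabla\vartheta\ge\frac\vartheta\lambda,\qquad|\dive_*\cV-3|\le\frac8\lambda .
\end{equation}
Next, $\partial_1\cV=1+h+z_1h'$, $\partial_2\cV=i+iz_1h'$ and $|z_1h'|\le4\vartheta/\lambda$. Hence
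\begin{align*}
(\cL_0W)_{(j)}={}&-\cV\cdot\nabla W_{(j)}+(2-N-jh_1)W_{(j)}-jh_2W_{(j-1)}\\
&+O_N\Big(\frac\vartheta\lambda|\nabla^NW|+\sum_{l<N}\lambda^{l-N-1}|\nabla^lW|\Big).
\end{align*}
Multiply by $c_j^2\overline{W_{(j)}}$, take real parts, sum and integrate by parts. The terms with $h_1$ have a good sign. Since $jc_j\le c_{j-1}$, the terms with $h_2$ contribute at most $2Q/\lambda$. By \eqref{flow}, the total coefficient of $Q$ is at most
\[
2-N+\frac32+\frac4\lambda+(N-5)\Big(1-\frac1\lambda\Big)+\frac2\lambda+\Big(C_N-\frac\Lambda2\Big)\frac\vartheta\lambda ,
\]
with $C_N$ independent of $\Lambda$. Choose $\Lambda=2C_N$, and apply Young's inequality to the terms with $l<N$. We obtain
\begin{equation}\label{d1}
[\cL_0W,W]\le-\frac32[W,W]-(N-12)\int\frac{Q(W)}\lambda\,\dd\mathfrak m+C_N\cR(W).
\end{equation}

\step{Step 2: The nonlocal part.} Let $w=\cK W$ and $\theta=e^{-\Lambda\vartheta/2}\lambda^{N-9/2}$. Then
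\[
\Delta_*(\theta w)=\dive_*\big(\theta G[W]+w\nabla\theta\big)+\nabla\theta\cdot(\nabla w-G[W]).
\]
Apply Lemma \ref{top} with $n=N$, first with $\theta\chi(z/L)$ in place of $\theta$, and then let $L\to\infty$. Every term in which $\theta$ or $h$ is differentiated is bounded by $C_N\cR(W)^{1/2}$. Up to such terms, $|G[W]_{(j)}|\le C\lambda^{-1}(|W_{(j)}|+|W_{(j+1)}|)$ with an absolute constant $C$.

Multiply the $j$-th inequality of Lemma \ref{top} by $c_j$ and take the $\ell^2$ norm in $j$. The $c_j$ are nonincreasing, and $2c_j\le\frac12c_{j-2}$. So the terms $w_{(j-2)}$ are absorbed, and
\[
\int\lambda Q(w)\,\dd\mathfrak m\le C_*\int\frac{Q(W)}\lambda\,\dd\mathfrak m+C_N\cR(W),
\]
where $C_*$ does not depend on $N$ or $\Lambda$. Consequently
\begin{equation}\label{d2}
[\cK W,W]\le\frac{C_*+1}2\int\frac{Q(W)}\lambda\,\dd\mathfrak m+C_N\cR(W).
\end{equation}

\step{Step 3: Conclusion.} Fix $N\ge13+C_*$, and give $\cH$ the equivalent inner product $\langle\cdot,\cdot\rangle=[\cdot,\cdot]+\langle\cdot,\cdot\rangle_{N-1,7/2}$. For derivatives of order $l<N$, the calculation of Step 1 gives the coefficient $2-l+\frac32+(l-5)=-\frac32$. The errors carry a factor $\lambda^{-1}$; they and the contribution of $\cK$ are bounded by $C\cR(W)$. With \eqref{d1}-\eqref{d2}, this yields
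\[
\langle\cL W,W\rangle\le-\tfrac32\langle W,W\rangle+C\cR(W).
\]
By \eqref{K} and the compact embeddings in Lemma \ref{A1}, $C\cR(W)=\langle\mathcal CW,W\rangle$ for a compact operator $\mathcal C$. Thus $\|e^{s(\cL-\mathcal C)}\|\le e^{-3s/2}$, and Lemma \ref{A4} applies to the complexification of $\cL$. Choose $\mu\in(1,\frac{11}{10})$ so that no eigenvalue has real part $-\mu$. Let $\mathsf P$ be the spectral projection for the eigenvalues with larger real part. The inner product on $\cH_u$ is obtained from a Jordan basis with small off-diagonal entries.
\end{proof}

From now on $N$ and $\mu$ are fixed, and so is a number $\nu\in(3,2+\mu)$. By density, there is a linear map $\iota:\cH_u\to\cH\cap C_c^\infty(\bar\Pi)$ with $\mathsf P\iota=\mathrm{id}$.

\section{Local existence and uniqueness, and the initial data}\label{s4}

\subsection{Local existence and uniqueness}

Data $(U_0,\eta_0)\in C^\infty(\bar\cO)$ with $\det D\eta_0>0$ on $\bar\cO$ are called \emph{compatible} if all the derivatives $\partial_t^lU(0)$, computed in $\cO$ from \eqref{lag}, extend to functions in $C^\infty(\bar\cO)$. We need a $C^\infty$ version of the local theory of \cite{LWX2}, with a continuation criterion.

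\begin{Proposition}\label{lwp}
Compatible data generate a unique smooth solution of \eqref{lag} on a maximal interval $[0,T_*)$. Suppose that $t_1\le T_*$ is finite and
\[
\|\eta(t)\|_{C^2}+\|U(t)\|_{C^1}+\|1/J(t)\|_{L^\infty}\le K\quad\text{for }t<t_1 .
\]
Then $t_1<T_*$, and each derivative of the solution is bounded on $[0,t_1]$ in terms of $K$, $t_1$ and finitely many derivatives of the data.
\end{Proposition}

\begin{proof}
Let $|\cdot|_{j;t}$ be the norm of the parabolic H\"older space $C_p^{j,1/2}([0,t]\times\bar\cO)$. Smooth solutions of $m_0v_t=\dive(m_0(A\nabla v+G))$ satisfy
\begin{equation}\label{tame}
|v|_{j+1;t}\le C_j\big(1+|G|_{j;t}+|A|_{j;t}\|\nabla v\|_{L^\infty}+\|v\|_{L^\infty}\big).
\end{equation}
Here $C_j$ depends only on the ellipticity, on $|A|_{0;t}$ and on derivatives of $v,A,G$ at $t=0$. To see this, cut off on small cylinders, freeze $A$, and use Lemma \ref{A3} with constant coefficients. Then apply the product rule $|\varphi\varphi'|_j\le C(|\varphi|_j\|\varphi'\|_{L^\infty}+\|\varphi\|_{L^\infty}|\varphi'|_j)$. The term containing the oscillation of $A$ is absorbed, and intermediate norms are removed by interpolation. Moreover, if $v$ vanishes to infinite order at $t=0$, Minkowski's inequality gives
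\begin{equation}\label{volt}
\Big|\int_0^{\,\cdot}\nabla v\Big|_{j;t}\le C\int_0^t|v|_{j+1;t'}\,\dd t' .
\end{equation}

By Borel's lemma, choose a smooth $U^0$ with the time derivatives prescribed by the data. Given $U^l$, put $\eta^l=\eta_0+\int_0^tU^l$. Let $U^{l+1}$ be the weak solution, with initial value $U_0$, of the first equation in \eqref{lag} with $\bA,\bP$ formed from $\eta^l$. It exists by the Galerkin method. By induction, $U^{l+1}-U^0$, extended by zero to $t<0$, solves an equation with smooth coefficients and a smooth source. Every smooth source has the form $\dive(m_0G)+m_0F$ with smooth $G,F$, because $\nabla m_0\ne0$ on $\partial\cO$. By Lemma \ref{A3}, $U^{l+1}-U^0$ is smooth and vanishes to infinite order at $t=0$.

By Lemma \ref{A3}, the energy estimate and \eqref{volt}, the iteration is a contraction on a ball of $C_p^{1,1/2}$ for a short time. On this time interval, \eqref{tame}-\eqref{volt} give
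\[
|U^{l+1}|_{j+1;t}\le C_j\Big(1+\int_0^t|U^l|_{j+1;t'}\,\dd t'\Big)\quad\text{for all }j .
\]
So the iterates are bounded in every norm, and the limit is smooth. Under the stated bound, the same inequality holds on $[0,t_1)$ with $U$ on both sides. By Gr\"onwall's inequality the solution extends smoothly to $t_1$. Its values there are compatible, so it continues.

Finally, the difference $\tilde U$ of two solutions with the same data satisfies
\[
\frac{\dd}{\dd t}\int m_0|\tilde U|^2+c\int m_0|\nabla\tilde U|^2\le Ct\int_0^t\!\!\int m_0|\nabla\tilde U|^2,
\]
and hence vanishes. This uses only bounds on $\nabla U$, $D\eta$ and $1/J$, so uniqueness also holds among classical solutions.
\end{proof}

By uniqueness, symmetric data give symmetric solutions.

\subsection{A finite-dimensional family of initial data}

Let $\cB$ be the closed unit ball of the Euclidean space $\cH_u\times\RR$. For $p=(\omega,\beta)\in\cB$ and at $\tau=\tau_0$, set
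\begin{equation}\label{data}
\begin{gathered}
W^{\rm in}(x)=\tau_0^{2+\mu}(\iota\omega)(x/\tau_0),\qquad\eta_0=f+\eps\Psi+W^{\rm in},\\
v^\flat=\eps\psi+\cK W^{\rm in}+\tau_0^{1/10}\beta q,\qquad U^\flat=\chi\,(v^\flat-2ix_2).
\end{gathered}
\end{equation}
We always choose $\eps$ small first, and then $\tau_0$ small depending on $\eps$. All constants below are independent of $\tau_0$ and $p$. Note that $W^{\rm in}\in\cS^3$ is supported in $B_{1/2}$, and
\begin{equation}\label{Win}
\|W^{\rm in}\|_{N,\nu}\le C\tau_0^{2+\mu-\nu}.
\end{equation}
At $t=0$ we therefore have $E\in\cS^1$, $|E|\le C\eps$ and $\det D\eta_0>0$.

\begin{Lemma}\label{prep}
There is a symmetric $U_0\in\cS^1$, continuous in $p$ with values in $C^\infty(\bar\cO)$, such that $U_0=U^\flat$ on $\partial\cO$ and $(U_0,\eta_0)$ is compatible. In every rescaled cell at $t_*=0$,
\begin{equation}\label{jets}
\|\partial_{t'}^lU'(0)\|_{C^j}\le C_{jl}\,r^2\qquad(l\ge1,\ j\ge0).
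\end{equation}
In particular, $k(0)=1$ and $|a(0)|\le C/\lambda$.
\end{Lemma}

\begin{proof}
\step{Step 1: The residual.} By \eqref{scale} and \eqref{K}, $\|\cK W^{\rm in}\|_{n,7/4}\le C_n\tau_0^{\mu-3/4}$ for every $n$. Since $\tau_0^{\mu-3/4}\le\lambda^{1/4}$, we get $v^\flat\in\cS^2$. By Lemma \ref{mode}, $\Delta_*v^\flat=\dive_*G[\eps\Psi+W^{\rm in}]$. Hence, in $B_{1/2}$,
\[
\dive_*(A\nabla U^\flat)=\dive_*\big((A-I)\nabla v^\flat-2i(A-I+E+E^\top)e_2\big),
\]
and the field in parentheses is in $\cS^2$. Also $m_0\bP\in\cS^3$. So $\dive(m_0(\bA\nabla U^\flat-\bP))\in\cS^2$; outside $B_{1/2}$ this is trivial. In other words, the pair $(U^\flat,\eta_0+tU^\flat)$ solves \eqref{cell} up to an error whose derivatives at $t=0$ are all $O(r^2)$.

\step{Step 2: Correction at the boundary.} Let $\xi$ be the distance to $\partial\cO$ and $\ell$ the arc length. We seek a formal solution
\[
U=\sum_{j,l\ge0}U_{jl}(\ell)\,\xi^jt^l,\qquad\eta=\eta_0+\int_0^tU,
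\]
with $U_{00}=U^\flat|_{\partial\cO}$ and $U_{0l}=0$ for $l\ge1$. In the coefficient of $\xi^jt^l$ in \eqref{lag}, the unknown $U_{j+1,l}$ is multiplied by
\[
(j+1)^2\,\partial_\xi m_0\;\bA\nabla\xi\cdot\nabla\xi\,\big|_{\xi=t=0}>0 .
\]
The other terms form a polynomial in finitely many $U_{j'l'}$ and their derivatives, where either $j'\le j$, or $j'=j+1$ and $l'<l$. So the series exists and is unique. In a rescaled cell, the displayed factor is bounded below and the coefficients of the polynomial are uniformly smooth. By Step 1 and induction, each rescaled coefficient differs from that of $U^\flat$ by $O(r^2)$, with all derivatives. Thus $b_j=U_{j0}-\partial_\xi^jU^\flat|_{\xi=0}/j!$ satisfies $|\partial_\ell^nb_j|\le C_{jn}\lambda^{3-j-n}$. Put
\[
U_0=U^\flat+\sum_{j\ge1}\chi(L_j\xi/\lambda)\,b_j\,\xi^j .
\]
If $L_j$ is large enough in terms of the constants $C_{jn}$, the sum converges in every $C^n$, uniformly in $p$, and belongs to $\cS^3$.

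By induction on $l$, the smooth function $m_0\partial_t^lU(0)$ has the Taylor series in $\xi$ given by the formal solution. It therefore vanishes on $\partial\cO$, and $\partial_t^lU(0)$ is smooth. In a rescaled cell, division by $m'$ costs one derivative. Step 1 and $U_0-U^\flat\in\cS^3$ now give \eqref{jets} for $l=1$. For larger $l$, differentiate \eqref{cell} in $t'$. Every term on the right contains either a time derivative of $U'$ of order between $1$ and $l-1$, or the factor $r^3$.
\end{proof}

\section{Uniform estimates up to the singular time}\label{s5}

Consider the solution with the data of Lemma \ref{prep}. With $s=-\log\tau$, define
\[
\hat W(s,\cdot)=\tau^{-2}(\chi W)(\tau\,\cdot)\in\cH,\qquad\tilde b=\tfrac12\partial_2^2\re U(t,i\tau^{1/4}),\qquad\Theta=\big(\tau^{-\mu}\mathsf P\hat W,\ \tau^{-1/10}\tilde b\big).
\]
Since $\psi$ and $\cK W^{\rm in}$ are purely imaginary, \eqref{data} gives $\Theta|_{t=0}=p$.

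Throughout this section we assume that the solution exists on $[0,t_1]$, that $\tau>0$ there, and that, in the coordinate $z$,
\begin{equation}\label{boot}
\|W\|_{N,\nu}\le\eps,\qquad\|U(t)-U_0\|_{C^1(\bar\cO)}\le\tfrac12,\qquad|\Theta|\le2 .
\end{equation}
Constants are independent of $t_1$. It follows at once that
\begin{equation}\label{basic}
\tfrac34\le k\le\tfrac54,\qquad t_1\le2\tau_0,\qquad\|U\|_{C^1}\le C,\qquad\|E\|_{N-1,3/4}+\|A-I\|_{N-1,3/4}\le C_0\eps,
\end{equation}
where $C_0$ is independent of $\eps$. For $A$ we have summed its power series in the algebra $H^{N-1}_{3/4}(\cO)$.

\subsection{Estimates on the acceleration}

\begin{Lemma}\label{acc}
$|\nabla^ja|\le C\lambda^{-5/4-j}$ for $0\le j\le N-2$.
\end{Lemma}

\begin{proof}
\step{Step 1: An $L^4$ estimate.} Differentiate \eqref{lag} in $t$. In Eulerian form the result is
\[
\rho(a_t+u\cdot\nabla_ya)=\dive_y\big(\rho(\nabla_ya+H)\big),\qquad|H|\le C\big(|\nabla_yu|^2+\rho|\nabla_yu|\big).
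\]
By \eqref{basic}, $\rho\,\dd y=m\,\dd z\sim\lambda^2d\,\dd z$ and $|\nabla_y\,\cdot|\sim\lambda^{-1}|\nabla_z\,\cdot|$. In particular $|H|\le C\lambda^{-2}$. Test with $|a|^2a$; there is no boundary term, since $\rho$ vanishes on the boundary. As $\int d\,\lambda^{-2}\dd z\le C$, Young's and H\"older's inequalities give
\[
\frac{\dd}{\dd t}\int m|a|^4\dd z+c\int d\,|a|^2|\nabla a|^2\dd z\le C\int\frac{d\,|a|^2}{\lambda^2}\dd z\le C\Big(\int\frac{d\,|a|^4}{\lambda^2}\dd z\Big)^{1/2}.
\]
Hardy's inequality in $\RR^3$, applied to $\chi|a|^2$, gives
\[
\int\frac{d\,|a|^4}{\lambda^2}\dd z\le C\int d\,|a|^2|\nabla a|^2\dd z+C\int m|a|^4\dd z .
\]
Initially $\int m|a|^4\dd z\le C\int d\,\lambda^{-2}\dd z\le C$, by Lemma \ref{prep}. Gr\"onwall's inequality yields
\begin{equation}\label{L4}
\int m|a|^4\,\dd z\le C\quad\text{on }[0,t_1].
\end{equation}

\step{Step 2: Regularity in a cell.} Fix a cell at a time $t_*\le t_1$, and consider \eqref{cell} for $\max\{0,t_*-r^4\}\le t\le t_*$. This interval has length at most $\min\{r^4,2\tau_0\}$, which is much smaller than $r$. Since $\tilde V\in\cS^0$, the rescaled map from the labels to the current coordinate $z$ is close to the identity, with all spatial derivatives bounded. Also $\lambda\sim r$ along the particles of the cell.

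By \eqref{boot} and Lemma \ref{A1}, $D\eta'$ is bounded in $C^{N-3,1/2}$ in space, uniformly in time. Both $(D\eta')^{-1}$ and $\nabla U'$ are bounded. By \eqref{L4},
\begin{equation}\label{L4c}
\|a\|_{L^4(m'\dd x')}\le Cr^{-5/4}.
\end{equation}
As $U'_{t'}=r^3a$, the function $U'$ minus a suitable constant is bounded in $L^2(m'\dd x'\dd t')$.

We now apply Lemma \ref{A3} repeatedly on shrinking cylinders. If a cylinder reaches $t=0$, the initial terms are controlled by \eqref{jets}. Because $\partial_{t'}D\eta'=r^3DU'$, the matrix $D\eta'$ is bounded in $C_p^{0,1/2}$. Hence so is $\nabla U'$. Suppose that $\nabla U'$ is bounded in $C_p^{j-1,1/2}$, where $1\le j\le N-3$. The same identity and the spatial bound show, by interpolation, that $D\eta'$ is bounded in $C_p^{j,1/2}$. Lemma \ref{A3} then bounds $\nabla U'$ in $C_p^{j,1/2}$. Thus $D\eta'$ and $\nabla U'$ are bounded in $C_p^{N-3,1/2}$.

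Finally, differentiating \eqref{cell} gives
\[
m'a_{t'}=\dive\big(m'(\bA'\nabla a+H')\big),\qquad H'=r^{-3}\big(\bA'_{t'}\nabla U'-r^2\bP'_{t'}\big).
\]
Each of $\bA'_{t'}$ and $\bP'_{t'}$ contains the factor $r^3DU'$, so $H'$ is bounded in $C_p^{N-3,1/2}$. By \eqref{jets}, all rescaled derivatives of $a$ at $t=0$ are $O(r^{-1})$. Lemma \ref{A3} and \eqref{L4c} bound $a$ in $C_p^{N-2,1/2}$ by $Cr^{-5/4}$.
\end{proof}

\subsection{Elliptic estimates on the velocity}

\begin{Lemma}\label{vel}
If $\eps$ is small enough, then $\|v\|_{N,7/4}\le C$. Moreover, on $\Pi$,
\begin{equation}\label{dec}
\chi w=\cK(\chi W)+bq+R,\qquad\|R\|_{N,5/2}\le C,
\end{equation}
with a real coefficient $b=b(t)$, and
\begin{equation}\label{b}
|b|\le C\tau^{1/10},\qquad|\partial_s\tilde b|\le C\tau^{1/8}.
\end{equation}
\end{Lemma}

\begin{proof}
\step{Step 1: The bound for $v$.} By Lemma \ref{acc}, $|f'|^2a$ is bounded in $H^{N-2}_{1/2}$, since $\frac12<2-\frac54$. By \eqref{coef} and \eqref{basic}, $\nabla_z\rho$ is the sum of an element of $\cS^0$ and a bounded element of $H^{N-2}_{3/4}$. Hence
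\begin{equation}\label{F0}
\|F_0\|_{N-2,1/2}\le C .
\end{equation}
Write \eqref{mom} as $\dive(\varrho(\nabla v-G))=\varrho(F_0+2i\partial_2\chi)$, with
\[
G=(I-A)(\nabla v-2ie_2)+2i(1-\chi)e_2 .
\]
Lemma \ref{ell} ii), \eqref{norm} and \eqref{basic} give $\|v\|_{N,7/4}\le C+C_1\eps\|v\|_{N,7/4}$, where $C_1$ is independent of $\eps$. The last term is absorbed.

\step{Step 2: The decomposition.} Write $(I-A)(\nabla v-2ie_2)=G[\eps\Psi+W]+G'$. The remainder $G'$ consists of $(I-A)\nabla v$ and of terms at least quadratic in $E$. Each factor is bounded in $H^{N-1}_{3/4}$, so $\|G'\|_{N-1,3/2}\le C$. By Lemma \ref{mode},
\[
\Delta_*w=\dive_*(G[W]+G')+F_0\quad\text{in }B_1 .
\]
Put $b=\frac12\partial_2^2w(0)$, which is real by symmetry, and define $R$ by \eqref{dec}. Then $R\in H^N_{5/2}(\Pi)$, and $R=\partial_2R=\partial_2^2R=0$ at the origin by \eqref{norm}. It solves $\Delta_*R=\dive_*(\chi G')+\chi F_0$, up to commutators with $\chi$. These are supported in $\frac12\le|z|\le1$ and are bounded by Step 1 and \eqref{boot}. Lemma \ref{ell} i) and \eqref{F0} prove \eqref{dec}.

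\step{Step 3: The coefficient $b$.} In $B_{1/2}$ we have $\re U=U(t,0)+k(bq+\re R)$. At $z=i\tau^{1/4}$, \eqref{dec} gives $|\nabla^2R|\le C\tau^{1/8}$ and $|\nabla^3R|\le C\tau^{-1/8}$. Therefore $\tilde b=kb+O(\tau^{1/8})$, and $|\Theta|\le2$ gives the first bound in \eqref{b}. Boundary points are particles, and $\dd t/\dd s=\tau/k$. Hence, by Lemma \ref{acc},
\[
\partial_s\tilde b=\Big(\frac\tau{2k}\partial_2^2\re a-\frac{\tau^{1/4}}8\partial_2^3\re U\Big)(t,i\tau^{1/4})=O(\tau^{3/16})+O(\tau^{1/8}).\qedhere
\]
\end{proof}

\subsection{Improvement of the a priori assumptions}

\begin{Proposition}\label{imp}
If $\tau_0$ is small enough, then on $[0,t_1]$:
\begin{gather}
\|W\|_{N,\nu}\le C\tau_0^{2+\mu-\nu},\label{i1}\\
\|U(t')-U(t)\|_{C^1(\bar\cO)}\le C\tau(t)^{3/16}\quad\text{for }t\le t'\le t_1,\label{i2}\\
\partial_s|\Theta|^2>0\quad\text{whenever }|\Theta|\ge\tfrac12 .\label{i3}
\end{gather}
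\end{Proposition}

\begin{proof}
\step{Step 1: The self-similar equation.} By \eqref{dec},
\[
(-\partial_\tau+V\cdot\nabla)(\chi W)=\cK(\chi W)+bq+R+W\,V\cdot\nabla\chi .
\]
By \eqref{ss}, \eqref{scale} and Lemma \ref{vel},
\begin{equation}\label{forced}
\|\hat W_s-\cL\hat W\|_{\cH}\le C(\tau|b|+\tau^{3/2})\le C\tau^{11/10}.
\end{equation}
The two components of $\Theta$ thus satisfy
\[
\partial_s\Theta_1=(\cL+\mu)\Theta_1+O(\tau^{11/10-\mu}),\qquad\partial_s\Theta_2=\tfrac1{10}\Theta_2+O(\tau^{1/40}).
\]
Proposition \ref{dich} gives \eqref{i3}. Initially $\|\hat W\|_\cH\le C\tau_0^\mu$. By Duhamel's formula, Proposition \ref{dich} and \eqref{forced}, $\|(I-\mathsf P)\hat W\|_\cH\le C\tau^\mu$. With $|\Theta|\le2$ we get $\|\hat W\|_\cH\le C\tau^\mu$.

\step{Step 2: The flow map.} Return to the variable $z$, and use \eqref{K}, \eqref{dec} and $\|bq\|_{N,5/2}\le C|b|\tau^{-1/2}$. Outside $B_{1/2}$, use \eqref{boot} and the bound for $v$. On $\cO$ we find
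\[
\|W\|_{N,7/2}+\|w\|_{N,5/2}\le C\tau^{\mu-3/2}.
\]
Differentiate $\cD W=w$ up to $N$ times. Since $\tilde V\in\cS^0$, $|\cD\lambda|\le C$ and $|\dive(d\,\tilde V)|\le Cd/\lambda$, the weighted energy estimate reads
\[
\Big|\frac{\dd}{\dd\tau}\|W\|_{N,\nu}\Big|\le C\|W\|_{N,\nu+1}+\|w\|_{N,\nu}\le C\tau^{5/2-\nu}\tau^{\mu-3/2}=C\tau^{1+\mu-\nu}.
\]
The exponent is larger than $-1$. Integration and \eqref{Win} give \eqref{i1}.

\step{Step 3: The velocity.} At fixed $z$ we have $\partial_tU=a-k\tilde V\cdot\nabla U$. By Lemmas \ref{acc} and \ref{vel}, $|\partial_tU|+|\partial_t\nabla U|\le C\lambda^{-9/4}$. Put $r=\tau(t)^{1/4}$, and note that $t'-t\le2\tau(t)$. For $|z|\ge r$, the changes of $U$ and $\nabla U$ between $t$ and $t'$ are at most $C\tau(t)r^{-9/4}=Cr^{7/4}$. On $|z|\le r$, the bound $|\nabla v|\le C\lambda^{3/4}$ shows that $U$ and $\nabla U$ oscillate by at most $Cr^{3/4}$ at each of the two times. This proves \eqref{i2}.
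\end{proof}

\section{Formation of the cusp}\label{s6}

\subsection{Proof of Theorem \ref{thm1}}\mbox{}

\step{Step 1: Choice of the parameter.} At $t=0$ the inequalities \eqref{boot} are strict. For small $\tau_0$, \eqref{i1}-\eqref{i2} improve the first two of them. While \eqref{boot} holds and $\tau$ is bounded below, the maps $\Phi_\tau^{\pm1}$ are uniformly smooth, and the criterion of Proposition \ref{lwp} is met. So for each $p\in\cB$ the solution exists and satisfies \eqref{boot} until either $\tau$ reaches $0$, or $|\Theta|$ reaches $2$ while $\tau>0$.

Suppose that the second case occurs for every $p$. By \eqref{i3}, there is exactly one earlier value $s(p)\ge s_0:=-\log\tau_0$ at which $|\Theta|=1$. We claim that $p\mapsto\Theta(s(p))$ is continuous.

Let $p_n\to p$, and fix $\bar s>s(p)$ before $|\Theta|$ reaches $2$ for the parameter $p$. By Proposition \ref{lwp}, the solutions for $p_n$ are bounded in $C^\infty$ for $s_0\le s\le s_n:=\min\{s(p_n),\bar s\}$. Every subsequence has a further subsequence along which $s_n\to s'$ and the solutions converge smoothly. By uniqueness the limit is the solution for $p$. It has $|\Theta|\le1$ up to $s'$, so $s'\le s(p)<\bar s$. Hence $s_n=s(p_n)$ for large $n$ and $|\Theta(s')|=1$. Thus $s'=s(p)$, which proves the claim.

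If $|p|=1$, then $s(p)=s_0$ and $\Theta(s_0)=p$. We have therefore retracted $\cB$ onto its boundary, which contradicts Brouwer's theorem. So for some $p$ the solution satisfies \eqref{boot} until $\tau$ vanishes. By \eqref{basic} this happens at a time $T\le2\tau_0$. Fix this $p$.

\step{Step 2: The expansions.} By \eqref{i2}, $k\to k_*\in[\frac34,\frac54]$, and so $\tau/(T-t)\to k_*$. By \eqref{i1} and Lemma \ref{vel},
\begin{equation}\label{pt}
|\nabla^jW|\le C\tau_0^{2+\mu-\nu}\lambda^{\nu-j},\qquad|\nabla^jv|\le C\lambda^{7/4-j}\qquad(j\le N-2).
\end{equation}
Together with \eqref{unk} and \eqref{coef}, this proves \eqref{exp}. At the origin $\det D_z\eta\sim\tau^2$. Also $\dive\tilde V=1/\tau$ there, so $\det D\Phi_\tau(0)=\tau_0/\tau$. Hence $J(t,0)\sim\tau_0\tau$.

\step{Step 3: No self-contact.} Let $z,z'$ lie in the convex set $\bar\cO\cap\{z_2\ge0\}$, and put $\lambda_*=\max\{\lambda(z),\lambda(z')\}$. Both $z+\tau$ and $z'+\tau$ lie in the closed first quadrant. Hence
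\[
|f(z)-f(z')|=|z-z'|\,|z+z'+2\tau|\ge\tfrac12\lambda_*|z-z'| .
\]
On the segment from $z$ to $z'$ we have $|\nabla(\eps\Psi+W)|\le C\eps\lambda_*$, with $C$ independent of $\eps$. So for small $\eps$,
\begin{equation}\label{inj1}
|\eta(z)-\eta(z')|\ge\tfrac14\lambda_*|z-z'| .
\end{equation}
Next, $\im W$ vanishes on $\{z_2=0\}$, so \eqref{pt} gives $|\im W|\le C\tau_0^{2+\mu-\nu}z_2\lambda^2$. Since $\lambda^2\le4((\tau+z_1)^2+z_2^2)$, we obtain for $z_2\ge0$, with $\eps$ and then $\tau_0$ small,
\begin{equation}\label{inj2}
\im\eta=z_2\big(2(\tau+z_1)+\eps(z_2^2-z_1^2)\big)+\im W\ge z_2\big(\tau+z_1+\tfrac\eps2z_2^2\big).
\end{equation}
Thus $\eta$ is injective on the upper half of $\bar\cO$, and it sends $\{z_2>0\}$ into the open upper half-plane. By symmetry it is injective on $\bar\cO$. As $J>0$, it is an embedding. \qed

\subsection{Proof of Theorem \ref{thm2}}

Put $\Omega(t)=\eta(t,\cO)$, $u=U\circ\eta^{-1}$ and $\rho=(m_0/J)\circ\eta^{-1}$. By Theorem \ref{thm1} and \eqref{m0}, this solves \eqref{sv} and satisfies i). In the coordinate $z$, the functions $\rho$, $U$ and their gradients are bounded, and $|(D_z\eta)^{-1}|\le C/\tau$. This gives ii).

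At $z=0$, \eqref{exp} gives
\begin{gather*}
D_z\eta=2\tau(I+o(1)),\qquad\partial_2^2\eta=-2+o(1),\\
D_zU=\operatorname{diag}(0,-2k)+o(1),\qquad\nabla_z\rho=(g,0)+o(1).
\end{gather*}
Hence $\tau^2|\kappa|\to\frac12$, $\tau|\nabla_y\rho|\to\frac g2$ and $\tau\dive u\to-k_*$. Since $\tau/(T-t)\to k_*$, iii) follows.

At fixed $z$, $\partial_t\eta=U-k\tilde V\cdot\nabla\eta$ is bounded. By \eqref{pt}, $\eta$ is bounded in $C^3(\bar\cO)$. So $\eta(t,\cdot)$ converges in $C^2(\bar\cO)$ as $t\to T$. The inequalities \eqref{inj1}-\eqref{inj2} persist with $\tau=0$. Hence the limit is injective, and it is an immersion away from the origin. On the boundary near the origin, \eqref{exp} becomes
\[
\eta(T,i\ell)=y_0(T)-\ell^2+i\eps\ell^3+O(|\ell|^\nu).
\]
By \eqref{inj2}, the wet region meets the real axis only in the image of $\{z_2=0\}$, which lies to the right of $y_0(T)$. So the interior of the cusp is dry, and iv) holds. Finally, the scaling in Remark \ref{scaling} turns $T$ into any prescribed positive time and preserves the mass and i)-iv). \qed

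\appendix

\section{Some basic lemmas}\label{app}

\begin{Lemma}\label{A1}
The following hold with constants independent of $\tau\in(0,1]$.
\begin{enumerate}
\item[$\mathrm{i)}$] $|\nabla^jv|\le C\lambda^{\sigma-j}\|v\|_{n,\sigma}$ for $j\le n-2$. On a rescaled cell, the $C^{n-2,1/2}$ norm of $v$ is at most $Cr^\sigma\|v\|_{n,\sigma}$.
\item[$\mathrm{ii)}$] $\|vv'\|_{n,\sigma+\sigma'}\le C\|v\|_{n,\sigma}\|v'\|_{n,\sigma'}$ for $n\ge2$. Multiplication by an element of $\cS^{\sigma'}$ is bounded from $H^n_\sigma$ to $H^n_{\sigma+\sigma'}$.
\item[$\mathrm{iii)}$] Let $\sigma<\sigma'$. Then $\|v\|_{n,\sigma'}\le\tau^{\sigma-\sigma'}\|v\|_{n,\sigma}$. On $\cO$, both $H^n_{\sigma'}$ and $\cS^{\sigma'}$ embed boundedly in $H^n_\sigma$.
\item[$\mathrm{iv)}$] $C_c^\infty(\bar\Pi)$ is dense in $H^n_\sigma(\Pi)$, and $H^n_\sigma(\Pi)$ embeds compactly in $H^{n-1}_{\sigma'}(\Pi)$ for $\sigma<\sigma'$.
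\end{enumerate}
\end{Lemma}

\begin{proof}
Decompose into the regions $\lambda\sim2^l\tau$ and rescale them to unit size. A function with one derivative in $L^2(z_1\dd z)$ is an axisymmetric $H^1$ function in $\RR^3$. Parts i), ii) and the compactness follow from $H^1\subset L^6$, $W^{1,6}\subset C^{0,1/2}$ and Rellich's theorem, applied to each derivative. Part iii) follows from $\lambda\ge\tau$ and from $\int_\cO d\,\lambda^{c-3}\dd z\le C(c)$ for $c>0$. For the density, see \cite{Kufner}.
\end{proof}

\begin{Lemma}[McOwen \cite{Mc}]\label{A2}
Let $\mathcal W^n_\sigma(\RR^3)$ have the norm $\sum_{j\le n}\|(1+|y|)^{j-\sigma-3/2}\nabla^jv\|_{L^2}$. If $\sigma>0$ is not an integer, then $\Delta:\mathcal W^2_\sigma\to\mathcal W^0_{\sigma-2}$ is onto, and its kernel consists of the harmonic polynomials of degree less than $\sigma$.
\end{Lemma}

In the next lemma, $C_p^{j,1/2}$ is the usual parabolic H\"older space, in which one time derivative counts as two space derivatives. The symbol $C_p^{-1,1/2}$ stands for $L^\infty$.

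\begin{Lemma}[Audrito-Fioravanti-Vita \cite{AFV1,AFV2}]\label{A3}
Let $\mathcal Q$ be the product of the time interval $(-1,0]$ with the part of a smooth domain inside a ball. Let $\mathcal Q'$ be a smaller concentric cylinder with the same final time. Let $m(x)$ be smooth and comparable to the distance to the boundary of the domain. Suppose that $A$ is symmetric and uniformly elliptic, and that $v$ is a weak solution, with the natural boundary condition, of
\[
mv_t=\dive\big(m(A\nabla v+G)\big)+mF\quad\text{in }\mathcal Q .
\]
Then for $j\ge0$,
\[
\|v\|_{C_p^{j+1,1/2}(\mathcal Q')}\le C\big(\|v\|_{L^2(\mathcal Q,m)}+\|G\|_{C_p^{j,1/2}(\mathcal Q)}+\|F\|_{C_p^{j-1,1/2}(\mathcal Q)}\big).
\]
The constant depends only on $j$, the geometry, $m$, the ellipticity and $\|A\|_{C_p^{j,1/2}(\mathcal Q)}$.

For a smooth solution that starts at an initial time inside the interval, the estimate holds up to that time. In this case one adds to the right-hand side the suprema of finitely many derivatives of $v,G,F$ at the initial time, and $C$ also depends on those of $A$.
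\end{Lemma}

\begin{proof}
Away from the boundary this is the classical Schauder estimate. Near the boundary, start from normal coordinates $(\xi,\ell)$, in which $m\,\dd x=\tilde m\,\dd\xi\,\dd\ell$. The new variable $\xi'=(2\int_0^\xi\tilde m)^{1/2}$ is smooth, and $m\,\dd x=\xi'\dd\xi'\dd\ell$. On cylinders that are open in time, the estimate is then \cite[Theorem 1.1]{AFV1} for $j=0$ and \cite[Theorem 1.1]{AFV2} for $j\ge1$, with weight exponent $1$.

To include the final time, extend $A,G,F$ with comparable norms. Continue $v$ as a weak solution on a slightly smaller ball, taking its reflection in time as lateral data. The local energy inequality bounds this continuation in $L^2$.

To include an initial time, extend $A$, $F$ and the flux $A\nabla v+G$ backward by their Taylor polynomials in $t$ of degree $j+1$. Extend $v$ by its Taylor polynomial of degree $j+2$, and define $G$ from the flux. Since $m$ does not depend on $t$, the equation continues to hold exactly, and $A$ stays elliptic on a fixed time interval.
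\end{proof}

\begin{Lemma}[{\cite[Chapter V, \S\S3-4]{EN}}]\label{A4}
Let $\cL$ generate a strongly continuous semigroup on a complex Hilbert space. Suppose that $\|e^{s(\cL-\mathcal C)}\|\le e^{-3s/2}$ for $s\ge0$, where $\mathcal C$ is compact. Then the part of the spectrum of $\cL$ with real part at least $-\frac54$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the complementary spectral subspace, $\|e^{s\cL}\|\le Ce^{-5s/4}$.
\end{Lemma}

\end{document}
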